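\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\fq}{\mathfrak q}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\SU}{SU}
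\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Torsion growth in complex hyperbolic manifolds]
{On torsion growth in arbitrary congruence covers of complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bergeron--Venkatesh conjecture on torsion growth, with constant coefficients, in degree $j$ for compact complex hyperbolic manifolds of simplest type and dimension $n\geq 4j^2+9j+6$. The congruence subgroups are arbitrary: they need not be principal, normal or nested. In the same range we obtain L\"uck approximation over every field.

The main geometric input is a bound on the Howe rank of mod $\ell$ cohomology. It yields enough linear relations among special cycles to compress their homology into a group of sublinear size.
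\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the size of the torsion in the homology of congruence covers of a compact ball quotient. We begin with the conjecture that we address.

Let $\Gamma$ be a cocompact arithmetic lattice in a semisimple Lie group, and let $\Gamma_k$ be a decreasing sequence of congruence subgroups with trivial intersection. The normalized rational Betti numbers of the $\Gamma_k$ converge to the $L^2$-Betti numbers, cf.~\cite{ABB}. The logarithm of the order of the torsion in $H_j(\Gamma_k,\Z)$ is $O([\Gamma:\Gamma_k])$. Bergeron and Venkatesh \cite[Conjecture 1.3]{BV} predict that it is $o([\Gamma:\Gamma_k])$ in every degree unless the Lie group has fundamental rank one. In particular, this should hold for $\SU(n,1)$. A companion question, going back to L\"uck \cite{Luck}, is whether Betti numbers over finite fields grow at the same rate as rational ones. By \cite{AOS}, neither statement can follow from nonpositive curvature alone.

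The published results that apply to general sequences of subgroups concern degrees below the rank. They cover non-uniform lattices below the rational rank \cite{ABFG}, and the first homology of lattices of higher rank \cite{AGN,FMW,Slu}. In rank one this range contains no positive degree.

For Shimura varieties there are also arithmetic results. Scholze's vanishing theorem for completed cohomology \cite{Sch} controls the mod $\ell$ Betti numbers in the principal tower of $\ell$-power level, cf.~\cite{CE}. Boyer \cite{Boy19} and Caraiani--Scholze \cite{CS17,CS24} prove vanishing theorems after localization at a generic system of Hecke eigenvalues. These do not bound the size of the non-generic part, which is what the conjecture asks for.

\subsubsection*{Ball quotients}
Let $E$ be a CM field with maximal totally real subfield $F\neq\Q$. Let $V$ be a hermitian space over $E$, of signature $(n,1)$ at one real place of $F$ and positive definite at the others, and put $G=\SU(V)$. Let $\Gamma\subset G(F)$ be the principal congruence subgroup of some level $\geq 3$ in the stabilizer of an $\mathcal O_E$-lattice. Its quotient $X=\Gamma\backslash\B$ of the complex $n$-ball is a compact complex hyperbolic manifold of simplest type. We prove the following.

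\begin{theorem}\label{main}
Assume that $n\geq 4j^2+9j+6$. Let $\Gamma_k\subset\Gamma$ be any congruence subgroups with $[\Gamma:\Gamma_k]\to\infty$. Then
\[
\frac{\log|H_j(\Gamma_k,\Z)_\tors|}{[\Gamma:\Gamma_k]}\longrightarrow 0,
\qquad
\sup_{\kappa}\frac{\dim_\kappa H_j(\Gamma_k,\kappa)}{[\Gamma:\Gamma_k]}\longrightarrow 0,
\]
where $\kappa$ runs over all fields.
\end{theorem}

For example, if $n\geq 19$, the torsion in the abelianization of a congruence subgroup is subexponential in its index. Some comments on the hypotheses are in order.

\begin{remark}
Nothing is assumed about the shape of the level. The theorem applies to the stabilizers of a line modulo a growing prime, to towers that deepen at a single place of $F$, and to levels that are eventually divisible by every prime. For this reason the Hecke operators in the proof are taken at auxiliary primes, away from the level.
\end{remark}

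\begin{remark}
The theorem covers degrees up to about $\frac12\sqrt n$ and, by Poincar\'e duality, the corresponding top degrees. We do not prove the conjecture in the remaining degrees, nor for non-trivial algebraic coefficient systems. The bound is quadratic because the step from degree $j-1$ to degree $j$ uses up $8j+5$ dimensions.
\end{remark}

\begin{remark}
The assumption of simplest type provides totally geodesic divisors. The result that we actually prove, Theorem~\ref{general}, allows coefficients with finite congruence monodromy, as the induction requires. It also shows that the covolume of $H_j(\Gamma_k,\Z)$ in real homology has logarithm $o([\Gamma:\Gamma_k])$.
\end{remark}

\subsubsection*{Shimura varieties}
Let $q$ be a prime that splits completely in $E$, and let $\fq$ be a place of $F$ above it. The group $G(F_\fq)\cong\SL_{n+1}(\Q_q)$ acts on the limit $X_\infty$ of all congruence covers of $X$. Following Howe \cite{How}, one can measure a representation of this group by the ranks of the matrices that occur in its Fourier expansion along abelian unipotent subgroups (Definition~\ref{rankdef}).

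\begin{theorem}\label{rank}
If $n\geq 3j$ and $\ell\neq q$, then $H^j(X_\infty,\overline{\F}_\ell)$ has rank at most $2j$.
\end{theorem}

The proof combines the perversity of nearby cycles with Artin vanishing on affine strata, a technique that we take from \cite{Boy19,CS17,CS24}. It also uses Boyer's results \cite{Boy09,Boy23} on the Lubin--Tate tower.

Here is how Theorem~\ref{main} is deduced; details are in \S\ref{argument}. By the Lefschetz theorem and induction on $j$, the $j$-th homology of a cover is generated, up to a small error, by special subvarieties of codimension $4j+2$. The group $H$ of such a subvariety commutes with a definite unitary group $Z$ in $4j+2$ variables. Theorem~\ref{rank} shows that translates of a cycle under $Z(F_\fq)$ satisfy so many relations that a random subfamily of density about $(\log q)/q$ determines them all. Imposing these relations on the coefficient module leaves a module of small size. The difference between imposing them on the coefficients and on the homology is measured by homology of degree $j-1$ with coefficients in a module of syzygies, and the induction hypothesis applies to that.

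To bound the order of the torsion, and not just its number of generators, we equip all groups with metrics and track arithmetic degrees as in \cite{Gra}. The use of commuting subgroups is familiar from \cite{AGN,ABFG}. The random sampling is of the kind used in \cite{KT} for locally decodable codes.

\subsubsection*{Organization}
Section~\ref{setup} sets up the formalism and ends with the main argument, which quotes results from the later sections. Section~\ref{divisors} proves a Lefschetz theorem with estimates. Section~\ref{orbits} studies the orbits of $H$ and $Z$ on congruence quotients. Section~\ref{infinite} proves Theorem~\ref{rank}, and Section~\ref{hecke} turns it into an estimate for special cycles.

\section{Ball quotients and their homology}\label{setup}

\subsection{Ball quotients}
We write $\A_f$ for the finite adeles of $F$. A \emph{base level} is a compact open subgroup $K_0=\prod_pK_{0,p}$ of $G(\A_f)$, the product being over rational primes, such that for some $p_0$ no element of $K_{0,p_0}$ has a root of unity $\neq1$ as an eigenvalue. Principal levels $\geq3$ are examples. Put $\Gamma=G(F)\cap K_0$ and $X=\Gamma\backslash\B$. By strong approximation, congruence subgroups of $\Gamma$ correspond to open subgroups $K\subset K_0$, and
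\[
X_\infty=G(F)\backslash(\B\times G(\A_f))
\]
is a $K_0$-torsor over $X$.

For a nondegenerate subspace $V_1\subset V$ and $H=\SU(V_1)$, put $K_H=K_0\cap H(\A_f)$ and $\Gamma_H=\Gamma\cap H(F)$. Then $K_H$ is again a base level. If $V_1$ has signature $(m,1)$, it defines a ball $\B_H\subset\B$. We call $X_H=\Gamma_H\backslash\B_H\to X$ a \emph{special subvariety} of dimension $m$. The group $\Gamma_H$ is the full stabilizer of $\B_H$ in $\Gamma$: an element of the stabilizer has finite order on the definite space $V_1^\perp$, so it acts trivially there.

Constants implied by $\ll$, and exponents written $O(1)$, may depend on $V$, $K_0$, $j$ and finitely many chosen special subvarieties. They never depend on a coefficient module or on an auxiliary prime.

\subsection{Normed groups}
A \emph{normed group} is a finitely generated abelian group $A$ with a Euclidean norm on $A_\R$. Subgroups and quotients carry the induced and quotient norms. Let $r(A)$ be the rank, and put
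\[
\deg A=\log|A_\tors|-\log\operatorname{covol}(A/A_\tors).
\]
For $A'\subset A$ we have $\deg A=\deg A'+\deg(A/A')$. Define
\[
h^+(A)=\max_{A'\subset A}\deg A',\qquad h^-(A)=\max_{A'\subset A}\bigl(-\deg(A/A')\bigr),
\]
and set $s^-=r+h^-$ and $s=r+h^-+h^+$. Note that $h^-(A)\geq0$ depends only on $A/A_\tors$, and that $h^+(A)\geq\log|A_\tors|$.

\begin{lem}\label{slopes}
Let $f\colon A\to B$ have norm at most $e^c$, where $c\geq0$. Let $A'\subset A$ and $A''=A/A'$.
\begin{enumerate}
\item If $\ker f$ is finite, then $h^+(A)\leq h^+(B)+\log|\ker f|+c\,r(A)$.
\item If $\coker f$ is finite, then $h^-(B)\leq h^-(A)+c\,r(B)$.
\item We have $h^\pm(A)\leq h^\pm(A')+h^\pm(A'')$, with equality for an orthogonal direct sum.
\item We have $h^+(A'')\leq h^+(A)+h^-(A')$ and $h^-(A')\leq h^-(A)+h^+(A'')$.
\item The kernel, image and cokernel of $f$ satisfy $s\ll(1+c)(s(A)+s(B))$.
\end{enumerate}
\end{lem}

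\begin{proof}
For (1), compare a subgroup of $A$ with its image in $B$. For (2), compare a quotient of $B$ with the image of $A$ in it, which has finite index. For (3), intersect a subgroup of $A$ with $A'$, respectively take the image of $A'$ in a quotient of $A$, and use additivity of the degree. Part (4) is additivity again. In (5), the image is bounded by (2). The cokernel is then bounded by (4), and the kernel by (4) together with (1) applied to $A/\ker f\to B$.
\end{proof}

The next lemma is a form of the usual determinant bound for torsion. The point is that $m'$ does not appear in the estimate.

\begin{lem}\label{adjoint}
Let $\tau$ be a normed group, with group of isometric automorphisms $\Aut\tau$. Let $f\colon\tau^{m'}\to\tau^m$ be given by a matrix over $\Z[\Aut\tau]$, and have norm at most $e^c$ with $c\geq 0$. Then $s(\coker f)\ll(1+c)\,m\,s(\tau)$.
\end{lem}

\begin{proof}
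The adjoint $f^*$ is also a matrix over $\Z[\Aut\tau]$, and $ff^*\colon\tau^m\to\im f$ has finite cokernel. Hence $h^-(\im f)\leq h^-(\tau^m)+2c\,r(\tau^m)$. Now use Lemma~\ref{slopes}(4).
\end{proof}

We call $f\colon A\to B$ \emph{bounded} if $\|f\|\ll1$. It has \emph{bounded lifts} if every $y\in B_\R$ has a preimage in $A_\R$ of norm $\ll\|y\|$.

\begin{lem}\label{compose}
If $f\colon A\to B$ and $g\colon B\to C$ have bounded lifts, then so does $gf$. Moreover $|\coker gf|\leq|\coker f|\,|\coker g|$, and
\[
s^-(\ker gf)\ll s^-(\ker f)+s^-(\ker g)+\log|\coker f|.
\]
\end{lem}

\begin{proof}
Only the last assertion needs proof. The subgroup $B'=\ker g\cap\im f$ has index at most $|\coker f|$ in $\ker g$, and the bijection $B'\to\ker gf/\ker f$ is bounded. Apply parts (4), (2) and (3) of Lemma~\ref{slopes}.
\end{proof}

A \emph{normed $K$-module} is a normed group with a continuous isometric action of $K$. Fix triangulations of $X$ and of its special subvarieties. For a normed $K_0$-module $\cN$, the chain groups of $X$ are orthogonal sums of copies of $\cN$, so $H_j(X,\cN)$ is a normed group. The differentials are bounded, as is the map on homology induced by any fixed map of spaces. Lemma~\ref{slopes}(5) gives the trivial bound
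\begin{equation}\label{trivial}
s(H_j(X,\cN))\ll s(\cN).
\end{equation}
If $\tau$ is a normed $K$-module, we regard $\Ind_K^{K_0}\tau$ as an orthogonal sum of $[K_0:K]$ copies of $\tau$. Its homology is $H_j(\Gamma\cap K,\tau)$.

\subsection{Admissible sequences}
For an open subgroup $K\subset K_0$, let $T(K)$ be the set of primes with $K_{0,p}\not\subset K$, and let $\lambda(K)$ be their product. For $n\geq2$, Lemma~\ref{largep} will show that $[K_0:K]\gg\lambda(K)$.

Our auxiliary primes must avoid the level, and their size depends on how many primes divide it. To keep track of this, fix a sequence $(t_k)$ of one of the following two kinds.
\begin{enumerate}
\item[(I)] We have $t_k=1$ for all $k$. In this case put $\delta(K)=[K_0:K]$.
\item[(II)] We have $t_k\to\infty$. In this case put $\delta(K)=\lambda(K)$.
\end{enumerate}
A sequence $\epsilon_k\geq0$ is \emph{tiny} if $t_k^c\epsilon_k\to0$ for every $c\geq0$.

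\begin{defn}
A sequence of nonzero normed modules $\cN_k=\Ind_{K_k}^{K_0}\tau_k$ is \emph{admissible} if
\begin{enumerate}
\item the sequence $\delta(K_k)^{-1}$ is tiny, and
\item there are sets of primes $T_k$, with $|T_k|/t_k$ bounded, such that for $p\notin T_k$ the group $K_{0,p}$ lies in $K_k$ and acts trivially on $\tau_k$.
\end{enumerate}
Given such a sequence, we call $x_k\geq0$ \emph{negligible} if $x_k/s(\cN_k)$ is tiny.
\end{defn}

Let $P_j(n)$ be the assertion that $s(H_j(X,\cN_k))$ is negligible for all $V$ of signature $(n,1)$, all base levels, all $(t_k)$ and all admissible sequences. Let $P_j^-(n)$ be the same assertion with $s^-$ in place of $s$. Put $n(j)=4j^2+9j+6$.

\begin{thm}\label{general}
The assertion $P_j(n)$ holds for $n\geq n(j)$.
\end{thm}

\subsection{The main argument}\label{argument}
We need three results. The first is proved in Section~\ref{divisors}.

\begin{thm}\label{lefschetz}
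There are finite disjoint unions $X_b$ of special subvarieties, for $b\geq0$, with the following properties. The components of $X_0$ have dimension $n-1$, and those of $X_b$ have dimension at least $n-b-1$. For $j\leq n-2$ and every normed $K_0$-module $\cN$, the map $f\colon H_j(X_0,\cN)\to H_j(X,\cN)$ has bounded lifts, and
\begin{align*}
\log|\coker f|&\ll\sum_{b=1}^{j}\bigl(s(H_{j-b}(X_b,\cN))+s(H_{j-b}(X_{b+1},\cN))\bigr),\\
s^-(\ker f)&\ll s^-(H_j(X_1,\cN)).
\end{align*}
\end{thm}

The second is the case $V_2=0$ of Corollary~\ref{transfer}.

\begin{thm}\label{restriction}
Let $\cN_k$ be admissible, and let $X_H$ be a special subvariety of dimension $m\geq2$. If $P_j(m)$ holds, then $s(H_j(X_H,\cN_k))$ is negligible. The same is true with $P_j^-$ and $s^-$.
\end{thm}

The third is proved in Section~\ref{hecke}. For an abelian group $A$, write $A^{(q)}$ for its quotient by the $q$-power torsion.

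\begin{thm}\label{compress}
Let $j\geq1$, and let $X_H$ be a special subvariety of codimension $4j+2$ and dimension $m\geq4j+2$. Assume $P_{j-1}(m)$. Let $\cN_k$ be admissible. Let $q_k\notin T_k$ be primes that split completely in $E$, are sufficiently large in terms of $X_H$ and $X$, and are at most a constant times a fixed power of $t_k$. Then for large $k$ the natural map factors into two bounded maps
\[
H_j(X_H,\cN_k)\longrightarrow B_k\longrightarrow H_j(X,\cN_k)^{(q_k)},
\]
where $s(B_k)\ll q_k^{-1/2}s(\cN_k)+x_k$ for a negligible sequence $x_k$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{general}]
First let $j=0$. Let $\cN=\Ind_K^{K_0}\tau$ and $d=[K_0:K]$. Then $H_0(X,\cN)$ is the group of coinvariants $\tau_K$, and its norm is uniformly equivalent to $d^{-1/2}$ times the quotient norm from $\tau$. Since $\Gamma\cap K$ has $\ll d$ generators, $\tau_K$ is the cokernel of a matrix $\tau^{m'}\to\tau$ of norm $\ll d^{1/2}$. Lemma~\ref{adjoint} gives
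\[
s(H_0(X,\cN))\ll s(\tau)\log(2d)=s(\cN)\log(2d)/d.
\]
Along an admissible sequence $1/d$ is tiny, so $P_0(n)$ holds.

Now let $j\geq1$, and assume the theorem in lower degrees. Put $z=4j+2$, so that $n(j-1)\geq z$ and $n(j)=n(j-1)+2z+1$. Suppose that $n\geq n(j-1)+z$. Apply Theorem~\ref{lefschetz} to $X$, then to the components of $X_0$, and so on, $z$ times in all. We get a finite disjoint union $Y$ of special subvarieties of dimension $n-z$ such that
\[
f_k\colon A_k=H_j(Y,\cN_k)\longrightarrow C_k=H_j(X,\cN_k)
\]
has bounded lifts.

Let $c$ be large. By the Chebotarev density theorem, there are distinct primes $q_k,q_k'\notin T_k$, completely split in $E$, lying between $ct_k^c$ and a constant multiple of $t_k^{c+2}$. Applying Theorem~\ref{compress} to the components of $Y$, we obtain bounded maps $A_k\to B_k\to C_k^{(q_k)}$ with
\begin{equation}\label{Bbound}
s(B_k)\ll(ct_k^c)^{-1/2}s(\cN_k)+x_k,
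\end{equation}
and likewise for $q_k'$. Here $x_k$ is negligible and the implied constant is independent of $c$. A sequence that satisfies a bound of the form \eqref{Bbound} for all large $c$ is negligible.

\emph{Step 1.} The map $B_k\to C_k^{(q_k)}$ has finite cokernel, so $s^-(C_k)\ll s(B_k)$ by Lemma~\ref{slopes}(2). This proves $P_j^-(n)$ for all $n\geq n(j-1)+z$.

\emph{Step 2.} Assume now that $n\geq n(j)$. Each of our $z$ applications of Theorem~\ref{lefschetz} was to varieties of dimension at least $n(j-1)+z+2$. Hence the components of the corresponding $X_1$ have dimension at least $n(j-1)+z$, and those of $X_b$ for $b\leq j+1$ have dimension at least $n(j-1)$. By Step 1, the induction hypothesis and Theorem~\ref{restriction}, the right-hand sides in Theorem~\ref{lefschetz} are negligible. By Lemma~\ref{compose}, so are $\log|\coker f_k|$ and $s^-(\ker f_k)$.

Let $B_k'\subset B_k$ and $C_k'\subset C_k^{(q_k)}$ be the images of $A_k$, and let $R_k$ be the kernel of $B_k'\to C_k'$. The map $\ker f_k\to R_k$ is bounded with finite cokernel, so $h^-(R_k)\ll s^-(\ker f_k)$. The bijection $C_k'\to B_k'/R_k$ is bounded, because $f_k$ has bounded lifts. Lemma~\ref{slopes} now gives
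\[
h^+(C_k^{(q_k)})\leq h^+(C_k')+\log|\coker f_k|\ll s(B_k)+s^-(\ker f_k)+\log|\coker f_k|.
\]
The same bound holds for $q_k'$. The $q_k$-power torsion of $C_k$ embeds in $C_k^{(q_k')}$, so
\[
h^+(C_k)\leq h^+(C_k^{(q_k)})+h^+(C_k^{(q_k')}).
\]
Thus $h^+(C_k)$ is negligible. With Step 1, this proves $P_j(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K_k$ be the closure of $\Gamma_k$ in $K_0$. We may pass to subsequences, so assume that $|T(K_k)|$ is either bounded or tends to infinity. In the first case take $t_k=1$. In the second take $t_k=|T(K_k)|$, and note that $\lambda(K_k)\geq t_k!$. In both cases $\cN_k=\Ind_{K_k}^{K_0}\Z$ is admissible, and $s(\cN_k)=[\Gamma:\Gamma_k]$. By Theorem~\ref{general}, the rank and the logarithm of the torsion of $H_i(\Gamma_k,\Z)$ are $o([\Gamma:\Gamma_k])$ for $i\leq j$. The assertion over fields follows from the universal coefficient theorem.
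\end{proof}

\section{Special divisors}\label{divisors}

In this section we prove Theorem~\ref{lefschetz}.

\subsection{An ample arrangement}
The following averaging argument is a case of one in \cite{Ven}.

\begin{lem}
There is an effective ample divisor $D$ on $X$ whose components are images of special subvarieties of dimension $n-1$.
\end{lem}

\begin{proof}
The group $G(\A_f)$ acts unitarily on the Hilbert space completion of the space of real harmonic $(1,1)$-forms on all congruence quotients of $\B$. Let $\xi$ be the class of one special divisor on $X$. The vector of least norm in the closed convex hull of $G(\A_f)\xi$ is fixed by $G(\A_f)$. It is therefore a harmonic form on $X$ whose pullback to $\B$ is invariant under $G(F)$, hence under $\SU(n,1)$. So it is a multiple of the invariant K\"ahler form. The multiple is positive, as all translates of $\xi$ have the same positive inner product with that form.

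The projection of each $g\xi$ to the $K_0$-invariants is a positive combination of special divisors on $X$. Some positive rational combination of special divisors is thus close enough to a K\"ahler class to be ample.
\end{proof}

The preimage of $D$ in $\B$ is a locally finite union of hyperplanes. Put
\[
X_b=\Gamma\Big\backslash\bigsqcup_{(L_0,\dots,L_b)}L_0\cap\dots\cap L_b,
\]
where the $L_i$ run independently over these hyperplanes. Then $X_b$ is a finite disjoint union of special subvarieties of the required dimensions, and $X_\bullet$ is a simplicial smooth projective variety over $D$.

\subsection{The estimates}

\begin{proof}[Proof of Theorem~\ref{lefschetz}]
The existence of bounded lifts is dual to the inequality $\|y\|\ll\|f^*y\|$ for $y\in H^j(X,\cN_\R^*)$. By the de Rham and Whitney maps, the simplicial norm on cohomology is equivalent to the $L^2$-norm on harmonic forms, cf.~\cite{Dod}. The estimates involved are local, so their constants do not depend on the orthogonal local system.

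Use a K\"ahler metric in the class of $D$. Multiplication by its K\"ahler form preserves harmonic forms and is pointwise injective on $j$-forms. Hence $\|y\|\ll\|[D]\cup y\|$. On the other hand, $[D]\cup y$ is a fixed linear combination of the Gysin images of the restrictions of $y$ to the components of $X_0$. The Gysin maps are bounded, being induced by fixed chain maps over the group rings. This proves the inequality.

Since $X\setminus D$ is affine, we have $H_i(X,D;\cN)=H^{2n-i}(X\setminus D,\cN)=0$ for $i<n$. Hence $H_i(D,\cN)\cong H_i(X,\cN)$ for $i\leq n-2$. Consider the Mayer--Vietoris spectral sequence
\[
E^1_{b,a}=H_a(X_b,\cN)\Longrightarrow H_{a+b}(D,\cN).
\]
Its differentials $d^1$ are bounded. After tensoring with $\Q$, it degenerates at $E^2$ and defines the weight filtration \cite[\S8.1]{Del}; to apply this result, pass to a finite Galois cover of $X$ that trivializes $\cN$. The homology of such a cover is pure. It follows that $E^2_{b,a}$ is finite for $b\geq1$ and $a+b\leq n-2$, and that $E^2_{0,j}\to H_j(X,\cN)$ has finite kernel.

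The last statement says that $d^1\colon H_j(X_1,\cN)\to\ker f$ has finite cokernel, which gives the bound for $s^-(\ker f)$. Moreover, $|\coker f|\leq\prod_{b=1}^j|E^2_{b,j-b}|$. The finite group $E^2_{b,j-b}$ embeds in the cokernel of $d^1\colon E^1_{b+1,j-b}\to E^1_{b,j-b}$, so Lemma~\ref{slopes}(5) bounds its order.
\end{proof}

\section{Orbits on congruence quotients}\label{orbits}

\subsection{Statements}
Let $V_1,V_2\subset V$ be orthogonal nondegenerate subspaces. Assume that $V_1$ has signature $(m,1)$ with $m\geq2$, and that $\dim V_1>\dim V_2\geq0$. Put $H=\SU(V_1)$ and $Z=\SU(V_2)$. For $K\subset K_0$ open, the group $K_H$ acts on the set of $K_Z$-orbits in $K_0/K$. The orbit of $gK$ has stabilizer
\[
K[g]=\mathrm{pr}_H(K_HK_Z\cap gKg^{-1})\subset K_H.
\]
We form $T$, $\lambda$ and $\delta$ of $K[g]$ with respect to $K_H$, and give $K_0$ total measure $1$. For $\gamma\in K_0$, let $\fix(\gamma,K)$ be the proportion of points of $K_0/K$ fixed by $\gamma$. If $q\notin T(K)$, this makes sense for any $\gamma\in G(F)$ that lies in $K_{0,p}$ for all $p\neq q$.

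\begin{prop}\label{orbitprop}
Assume that $\delta(K_k)^{-1}$ is tiny.
\begin{enumerate}
\item The sequence $\int_{K_0}\delta(K_k[g])^{-1}\,dg$ is tiny.
\item Let $q_k\notin T(K_k)$ be primes, and let $\gamma_k\in G(F)$ be non-central and lie in $K_{0,p}$ for $p\neq q_k$. In case \textup{(I)}, assume that the $\gamma_k$ lie in a finite set. In case \textup{(II)}, assume that there are positive integers $N_k$, bounded by a fixed power of $t_k$ for large $k$, such that $\gamma_k$ is non-central modulo every place prime to $N_k$. Then $\fix(\gamma_k,K_k)$ is tiny.
\end{enumerate}
\end{prop}

Part (2) is a weak form of estimates in \cite{ABB,FL}; we include the short proof. The consequence of (1) that we use is the following.

\begin{cor}\label{transfer}
Let $\cN_k=\Ind_{K_k}^{K_0}\tau_k$ be admissible. Let $\cM_k=\bigoplus_O\cM_{k,O}$ be normed $K_H$-modules, orthogonally and equivariantly graded by the $K_Z$-orbits $O\subset K_0/K_k$. Assume that $K_{H,p}$ acts trivially on $\cM_k$ for $p\notin T_k$, and that $s(\cM_{k,O})\leq ct_k^c\,|O|\,s(\tau_k)$ for a fixed $c$. If $P_j(m)$ holds, then $s(H_j(X_H,\cM_k))$ is negligible. The same is true with $P_j^-$ and $s^-$.
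\end{cor}

\begin{proof}
The module $\cM_k$ is an orthogonal sum of modules induced from the groups $K_k[g]$, one for each double coset $K_HK_ZgK_k$. Let $\epsilon_k$ be the integral in Proposition~\ref{orbitprop}(1). The double cosets with $\delta(K_k[g])^{-1}>\epsilon_k^{1/2}$ have total measure at most $\epsilon_k^{1/2}$, so their contribution is negligible by \eqref{trivial}.

Among the other nonzero summands $\cM$, choose for each $k$ one that maximizes $s(H_j(X_H,\cM))/s(\cM)$. These form an admissible sequence for $H$, so the maximum is tiny. We conclude because $s(\cM_k)\leq ct_k^cs(\cN_k)$. The proof for $s^-$ is identical.
\end{proof}

\subsection{Large primes}
For large $p$, the group $K_{0,p}$ is hyperspecial. Its reduction $\overline G_p$ is a product of groups $\SL_{n+1}$ or $\SU_{n+1}$ over the residue fields of $F$ above $p$. Write $\overline K_p$ for the image of $K$ in $\overline G_p$, and define $\overline H_p$ and $\overline Z_p$ similarly.

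\begin{lem}\label{largep}
Let $n\geq2$. If $p\in T(K)$ is sufficiently large, then $\overline K_p$ has index at least $p$ in $\overline G_p$. In particular, $[K_0:K]\gg\lambda(K)$. Moreover, an element of $\overline G_p$ that is non-central in every factor fixes a proportion $\ll p^{-1/2}$ of $\overline G_p/\overline K_p$.
\end{lem}

\begin{proof}
If $u\in K_{0,p}$ lifts a transvection $1+x$, then $u^p\equiv1+px$ modulo $p^2$, and such $x$ span the Lie algebra. Hence a closed subgroup of $K_{0,p}$ that surjects onto $\overline G_p$ is all of $K_{0,p}$. In particular, every non-trivial finite quotient of $K_{0,p}$ surjects onto a simple quotient of $\overline G_p$, and so has a non-abelian Sylow $p$-subgroup.

Suppose that $\overline K_p=\overline G_p$. Then $K\cap K_{0,p}$ is normal in $K_{0,p}$, and the quotient is a subquotient of $\prod_{p'\neq p}K_{0,p'}$. For $p>n+1$, the pro-$p$ subgroups of this product are abelian. Thus $K_{0,p}\subset K$, a contradiction. So $\overline K_p$ is proper. It has index at least $p$, because $\overline G_p$ is generated by elements of order $p$.

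Finally, by Gluck \cite{Glu}, non-trivial irreducible characters of quasi-simple groups of Lie type in characteristic $p$ satisfy $|\chi(g)|\ll p^{-1/2}\chi(1)$ for non-central $g$. Apply this to the constituents of the permutation character.
\end{proof}

\begin{lem}\label{radical}
We have $\int_{K_0}\lambda(K[g])^{-1}\,dg\ll\lambda(K)^{-1/3}$. If $\gamma$ is non-central modulo all places prime to $N$, then $\fix(\gamma,K)\ll(N/\lambda(K))^{1/3}$.
\end{lem}

\begin{proof}
For the second assertion, multiply the bounds of Lemma~\ref{largep} over the large primes $p\in T(K)$ that do not divide $N$.

For the first, let $p\in T(K)$ be large, and suppose that $p\notin T(K[g])$. Then $\Sigma=\overline H_p\overline Z_p\cap g\overline K_pg^{-1}$ surjects onto $\overline H_p$. So $\overline H_p/(\Sigma\cap\overline H_p)$ is a subquotient of $\overline Z_p$. The Sylow $p$-subgroups of a non-trivial quotient of $\overline H_p$ have nilpotency class $\dim V_1-1$, and those of $\overline Z_p$ have smaller class. Hence $\overline H_p\subset g\overline K_pg^{-1}$.

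This condition depends only on $g_p$, and by Lemma~\ref{largep} it holds with probability at most $Cp^{-1/2}$, for a constant $C$. By independence, the integral is at most the product of $p^{-1}+Cp^{-1/2}$ over the large primes $p\in T(K)$.
\end{proof}

\subsection{A fixed prime}

\begin{proof}[Proof of Proposition~\ref{orbitprop}]
Lemma~\ref{radical} settles case (II). Together with Lemma~\ref{largep} for $H$, it also settles case (I) when $\lambda(K_k)\to\infty$. In case (I) we may pass to subsequences. So we may assume that the sets $T(K_k)$ lie in a fixed finite set $T$, and that $\gamma_k=\gamma$ is constant.

The group $\prod_{p\in T}K_{0,p}$ has an open subgroup that is a product of pro-$p$ groups for distinct $p$. Closed subgroups of such a product are the products of their projections. Hence we may assume that, for one $p$, the projections $\Sigma_k\subset K_{0,p}$ of the $K_k$ have index tending to infinity and converge to a closed subgroup $\Sigma$. This limit is not open. Otherwise its Frattini subgroup would be open, and $\Sigma_k=\Sigma$ for large $k$. Let $\mathfrak g,\mathfrak h,\mathfrak z$ be the Lie algebras over $\Q_p$ of $K_{0,p},K_{H,p},K_{Z,p}$. The Lie algebra $\mathfrak s$ of $\Sigma$ is a proper subspace of $\mathfrak g$.

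For (1), suppose that $[K_H:K_k[g]]$ does not tend to infinity. Then infinitely many of the projections of the $K_k[g]$ to $K_{H,p}$ contain a fixed open subgroup. By compactness, $\mathfrak s'=(\mathfrak h\oplus\mathfrak z)\cap\Ad(g)\mathfrak s$ surjects onto $\mathfrak h$. So $\mathfrak h/(\mathfrak h\cap\mathfrak s')$ is a subquotient of $\mathfrak z$. Over $\overline{\Q}_p$, the simple factors of $\mathfrak h$ have larger dimension than those of $\mathfrak z$. Therefore $\mathfrak h\subset\Ad(g)\mathfrak s$. The conjugates of $\mathfrak h$ span $\mathfrak g$, so this is a proper Zariski closed condition on $g_p$, and it has measure zero. Dominated convergence gives (1).

For (2), the limit superior of $\fix(\gamma,K_k)$ is at most the measure of the analytic subset $\{g\in K_{0,p}:g^{-1}\gamma g\in\Sigma\}$. If this measure is positive, the set has interior. Differentiating there shows that $\mathfrak s$ contains $\Ad(g)^{-1}(1-\Ad\gamma)\mathfrak g$ for a Zariski dense set of $g$. These spaces span an ideal. It is all of $\mathfrak g$, because $\gamma$ is non-central at every place. This is a contradiction.
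\end{proof}

\section{The cohomology at infinite level}\label{infinite}

\subsection{Statements}
Fix distinct primes $q$ and $\ell$, and a character $\psi$ of $\Q_q$ with kernel $\Z_q$. We use the reduction map to identify $q$-power roots of unity in $\overline{\Q}_\ell$ and $\overline{\F}_\ell$.

Let $W$ be a finite-dimensional $\Q_q$-vector space. Subspaces $W'\subset W''\subset W$ define the abelian group
\[
U=\{1+x: x\in\Hom(W/W'',W')\}\subset\SL(W).
\]
Its characters are $\psi_\xi(1+x)=\psi(\operatorname{tr}\xi x)$, for $\xi\in\Hom(W',W/W'')$. We will use the following fact.
\begin{enumerate}
\item[$(*)$] A character of a compact open subgroup $U'\subset U$ and a character of a linear subspace of $U$ that agree on the intersection have a common extension to $U$.
\end{enumerate}

\begin{defn}\label{rankdef}
A smooth representation $\pi$ of $\SL(W)$ over $\overline{\F}_\ell$ or $\overline{\Q}_\ell$ has \emph{rank at most $b$} if, for all $U$ and $U'$ as above, every character of $U'$ that occurs in $\pi$ extends to some $\psi_\xi$ with $\operatorname{rank}\xi\leq b$.
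\end{defn}

This gives Theorem~\ref{rank} its meaning, with $W$ the completion of $V$ at a place of $E$ above $\fq$. The other place gives the dual space and the same notion. Since $U'$ is pro-$q$, taking an isotypic component for $U'$ is exact.

\subsection{The Lubin--Tate tower}
Let $\Psi^b_{h,m}$ be the $b$-th group of geometric vanishing cycles of the deformation space of the one-dimensional formal $q$-divisible group of height $h$ over $\overline{\F}_q$, with Drinfeld level $q^m$. Put $\Psi^b_h=\varinjlim_m\Psi^b_{h,m}$. This is a smooth representation of $\SL_h(\Q_q)$, and it contains $\Psi^b_{h,m}$ for $m\geq1$. We use two theorems of Boyer.

First, the groups $\Psi_h^b(\overline{\Z}_\ell)$ are torsion-free \cite{Boy23}. Second, $\Psi_h^b(\overline{\Q}_\ell)$ is described in \cite[Th\'eor\`eme 2.3.5]{Boy09}, according to representations of the division algebra of invariant $1/h$. The one corresponding to $\mathrm{St}_d(\pi)$, with $\pi$ cuspidal on $\GL_{h/d}$, contributes only in degrees $h-d\leq b\leq h-1$. When $d=h$, it contributes in degree $b$ a constituent of the induction of a character from the parabolic with Levi $\GL_1^b\times\GL_{h-b}$.

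\begin{lem}\label{LT}
If $b<h/2$, then $\Psi_h^b(\overline{\F}_\ell)$ has rank at most $b$.
\end{lem}

\begin{proof}
By torsion-freeness we may work with $\overline{\Q}_\ell$. It is enough to treat irreducible subquotients. Since $d$ divides $h$ and $d\geq h-b>h/2$, only $d=h$ contributes. So consider a representation induced from a character of the stabilizer of a flag $L_1\subset\dots\subset L_b$, with $\dim L_i=i$. A character of $U'$ occurring in it is trivial on the stabilizer in $U'$ of some such flag. By $(*)$, it extends to a character $\psi_\xi$ that is trivial on $\{1+x:x|_{L_b}=0\}$. The image of $\xi$ then lies in the image of $L_b$ in $W/W''$.
\end{proof}

\subsection{The special fibre}

\begin{proof}[Proof of Theorem~\ref{rank}]
Let $\chi$ be a character of $U'$ that occurs in $H^j(X_\infty,\overline{\F}_\ell)$. Choose a lattice $L\subset W$ stable under $U'$.

Consider the PEL Shimura varieties of the similitude group of $V$, over $\Z_q$, choosing the embedding into $\overline{\Q}_q$ so that the indefinite real place induces $\fq$. For one place $w$ above $\fq$, the group $A[w^\infty]$ of the universal abelian scheme has dimension $1$ and height $n+1$; we take $W=V_w$. The factors of $A[q^\infty]$ away from $\fq$ are \'etale or multiplicative. Let $\mathcal X_m$ be the integral model with Drinfeld level structure $L/q^mL\to A[w^m]$ and sufficiently deep \'etale level structure away from $\fq$. We need the following standard facts.
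\begin{enumerate}
\item[(a)] The scheme $\mathcal X_0$ is smooth and projective of relative dimension $n$, and $\mathcal X_m\to\mathcal X_0$ is finite, with an action of $\GL(L)$ \cite{Lan,Man}.
\item[(b)] Let $Y_e$ be the closed subset of the geometric special fibre of $\mathcal X_0$ where $A[w^\infty]$ has \'etale height at most $e$. Then $Y_n$ is the whole fibre, and $Y_{e-1}$ is the zero set in $Y_e$ of a section of a power of the ample Hodge bundle \cite{Box,GK}.
\item[(c)] Let $y$ be a closed point of the geometric special fibre of $\mathcal X_m$, of \'etale height $e$. The kernel of the level structure at $y$ is the image of $L\cap M$, for a subspace $M\subset W$ of dimension $h=n+1-e$. The elements of $\GL(L)$ that preserve $M$ and act trivially on $W/M$ fix $y$. The stalk $(R^b\Psi\,\overline{\F}_\ell)_y$ is $\Psi^b_{h,m}(\overline{\F}_\ell)$, and these elements act on it through $\GL(L\cap M)$.
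\end{enumerate}
For (c), see \cite[II.2, III.4, IV.2]{HT}. The argument there uses only the Serre--Tate theorem, the deformation theory of one-dimensional groups and Berkovich's comparison theorem, so it applies to our PEL datum.

The geometric generic fibres of the $\mathcal X_m$ contain a cofinal family of congruence covers of $X$ as connected components. Hence, for a suitable level, $\chi$ occurs in $H^j(Y_n,\mathcal G)$, where $\mathcal G$ is the pushforward of $R\Psi\,\overline{\F}_\ell$ from the special fibre of $\mathcal X_m$. The complex $\mathcal G[n]$ is perverse, by \cite{Ill} and finiteness.

Powers of the sections in (b) extend to $Y_n$. So $Y_n\setminus Y_j$ is a union of $n-j$ affine open subsets. By Artin vanishing and Mayer--Vietoris,
\[
H^i_c(Y_n\setminus Y_j,\mathcal G)=0\qquad\text{for }i<n-(n-j-1)=j+1.
\]
Thus $\chi$ occurs in $H^j(Y_j,\mathcal G)$. It therefore occurs in a stalk of $\mathcal H^b(\mathcal G)$ at a closed point of $Y_j$, for some $b\leq j$. This stalk is the direct sum of the stalks at the points $y$ above it.

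Let $U_M\subset U$ be the subspace $\Hom(W/W'',W'\cap M)$. By (c), for some $M$ of codimension at most $j$, the restriction of $\chi$ to $U'\cap U_M$ occurs in $\Psi^b_h(\overline{\F}_\ell)$. Here $U_M$ acts through its surjection onto $\Hom(M/(M\cap W''),W'\cap M)$. We have $h\geq n+1-j>2j$, so Lemma~\ref{LT} applies. It shows that $\chi|_{U'\cap U_M}$ extends to the character of $U_M$ given by a map $\eta\colon W'\cap M\to W/W''$ of rank at most $b$.

By $(*)$, the character $\chi$ extends to some $\psi_\xi$ with $\xi|_{W'\cap M}=\eta$. As $W'\cap M$ has codimension at most $j$ in $W'$, we get $\operatorname{rank}\xi\leq b+j\leq2j$.
\end{proof}

\section{Hecke relations among special cycles}\label{hecke}

In this section we prove Theorem~\ref{compress}.

\subsection{Statements}
Let $H=\SU(V_1)$ be as in that theorem. Put $a=2j+1$. Then $V_2=V_1^\perp$ is definite of dimension $2a<\dim V_1$; put $Z=\SU(V_2)$. Let $\cN=\Ind_K^{K_0}\tau=\bigoplus_{\omega\in\Omega}\cN_\omega$, where $\Omega=K_0/K$.

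Let $q$ be a large prime, completely split in $E$, such that $K_{0,q}$ lies in $K$ and acts trivially on $\cN$. Fix a place $\fq$ above $q$. Identify $Z(F_\fq)$ with $\SL_{2a}(\Q_q)$ so that $K_{Z,\fq}=\SL_{2a}(\Z_q)$, and put $\cV=Z(F_\fq)/K_{Z,\fq}$. Write $K_0^\fq$ for the part of $K_0$ away from $\fq$.

The group $\Lambda=Z(F)\cap K_0^\fq$ is torsion-free and discrete in $Z(F_\fq)$, so it acts freely on $\cV$. The number of orbits is at most $|Z(F)\backslash Z(\A_f)/K_Z|\ll1$. Through $K_0^\fq$, the group $\Lambda$ acts on $\cN$, commuting with $K_H$.

Let $U\cong M_a(\Q_q)$ be the upper triangular unipotent subgroup of $\SL_{2a}(\Q_q)$ with two blocks of size $a$, and let
\[
S=q^{-1}M_a(\Z_q)/M_a(\Z_q).
\]
The characters of $S$ are indexed by $M_a(\F_q)$. Let $\varepsilon$ be the idempotent of the set of invertible matrices. This set is stable under $\F_q^\times$, so $\phi=|S|\varepsilon$ lies in $\Z[S]$.

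Let $K_2\subset K_{Z,\fq}$ be the principal congruence subgroup of level $q^2$. For $u\in S$, right multiplication by $u$ gives a well-defined map $Z(F_\fq)/K_2\to\cV$. Define normed $K_H$-modules
\[
\cF=(\Z[\cV]\otimes\cN)_\Lambda,\qquad \cF'=(\Z[Z(F_\fq)/K_2]\otimes\cN)_\Lambda.
\]
They are orthogonal sums of $\ll1$, respectively $q^{O(1)}$, copies of $\cN$. The $K_H$-equivariant map
\[
\alpha\colon\cF'\to\cF,\qquad z\otimes v\mapsto\sum_{u\in S}\phi(u)\,zu\otimes v,
\]
has norm at most $q^{O(1)}$. Put $\overline\cF=(\coker\alpha)^{(q)}$.

Choose representatives $z$ for $\Lambda\backslash Z(F_\fq)/K_2$. Let $\cE_q$ be the finite set of $\gamma\in\Lambda$ such that $\gamma zu=zu'$ in $\cV$ for one of these $z$ and some $u\neq u'$ in $S$. It does not contain $1$.

\begin{prop}\label{relation}
There is a bounded map $\iota\colon H_j(X_H,\cF)\to H_j(X,\cN)$ whose restriction to the summand $H_j(X_H,\cN)$ at the base point of $\cV$ is the natural map. The image of $\iota\circ H_j(\alpha)$ consists of $q$-power torsion.
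\end{prop}

\begin{prop}\label{sampling}
If $\fix(\gamma,K)\leq q^{-1}|S|^{-2}$ for all $\gamma\in\cE_q$, then $s(\overline\cF)\ll q^{-1}(\log q)^2s(\cN)$.
\end{prop}

\subsection{Construction of the map}

\begin{proof}[Proof of Proposition~\ref{relation}]
Put $K'=K_0^\fq\times K_{H,\fq}$. This compact group commutes with $Z(F_\fq)$. So $Z(F_\fq)$ acts on $X_\infty/K'$, and on the local system defined there by $\cN$. For $z\in Z(F_\fq)$, consider
\[
\tilde\iota_z\colon X_H\to X_\infty/K',\qquad y\mapsto[y,z].
\]
It is the translate of $\tilde\iota_1$ by $z$, and it pulls $\cN$ back to $\cN$. Composing with the projection to $X$ gives maps $\iota_z\colon H_j(X_H,\cN)\to H_j(X,\cN)$. These depend only on the image of $z$ in $\cV$. An element $\gamma\in\Lambda$ fixes $\B_H$ pointwise, so $\iota_{\gamma z}\circ\gamma=\iota_z$. The $\iota_z$ therefore assemble to a map $\iota$.

Write $z=\gamma^{-1}g$ with $\gamma\in G(F)$ and $g\in K_0$. Then $\iota_z$ is induced by the isometric immersion $y\mapsto\gamma y$ of $X_H$ in $X$, together with the isometry $g$ of $\cN$. By Arzel\`a--Ascoli, isometric immersions $X_H\to X$ fall into finitely many homotopy classes. Hence $\iota$ is bounded, uniformly in $q$.

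Let $\ell\neq q$ and $\cN^\vee=\Hom(\cN,\Q_\ell/\Z_\ell)$. Regard $\varepsilon$ as a $\Z[1/q]$-valued idempotent measure on $U'=q^{-1}M_a(\Z_q)$. Any $\psi_\xi$ that extends the character of $U'$ attached to an invertible matrix has $\operatorname{rank}\xi=a>2j$. So by Theorem~\ref{rank}, $\varepsilon$ kills $H^b(X_\infty,\F_\ell)$ for $b\leq j$. By d\'evissage it kills $H^b(X_\infty,\cN^\vee)$. The Hochschild--Serre spectral sequence
\[
H^i(K',H^b(X_\infty,\cN^\vee))\Longrightarrow H^{i+b}(X_\infty/K',\cN^\vee)
\]
is $U'$-equivariant. Hence the idempotent $\varepsilon$ kills $H^j(X_\infty/K',\cN^\vee)$.

The pullback to $X_\infty/K'$ of a class $y\in H^j(X,\cN^\vee)$ is fixed by $M_a(\Z_q)$. It follows that $\sum_u\phi(u)\iota_{zu}^*y=0$ for every $z$. Dually, every homomorphism $H_j(X,\cN)\to\Q_\ell/\Z_\ell$ kills the image of $\iota\circ H_j(\alpha)$. As this holds for all $\ell\neq q$, that image is $q$-power torsion.
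\end{proof}

\subsection{Random sampling}

\begin{proof}[Proof of Proposition~\ref{sampling}]
We start with a single copy of $\Z[S]$. For a line $L\subset\F_q^a$, let $S_L$ be the quotient of $S$ whose characters are the matrices that kill $L$. It has order $q^{-a}|S|$. Consider the sum of the projections,
\[
\rho_0\colon\Z[S]\to\bigoplus_L\Z[S_L]=\Z^{m_0},\qquad m_0\leq|S|/(q-1).
\]
Partition the singular matrices into $\F_q^\times$-stable sets $\Xi_L$, with $\Xi_L$ consisting of matrices that kill $L$. Let $\varepsilon_L$ be the idempotent of $\Xi_L$. Multiplication by $|S|\varepsilon_L\in\Z[S]$ factors through $\Z[S_L]$. Summing over $L$, we get a map $\beta_0\colon\Z^{m_0}\to\Z[S]$ with
\[
\beta_0\rho_0=|S|-\phi.
\]
Both $\rho_0$ and $\beta_0$ have norm at most $q^{O(1)}$.

The module $\cF$ is an orthogonal sum of copies $\cF_x$ of $\tau$, indexed by $x\in\cC=\Lambda\backslash(\cV\times\Omega)$, and $|\cC|\ll|\Omega|$. Similarly, $\cF'$ is indexed by $\cP=\Lambda\backslash(Z(F_\fq)/K_2\times\Omega)$. To $\pi=(z,\omega)\in\cP$ attach the \emph{packet}
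\[
\pi S=\{(zu,\omega):u\in S\}\subset\cC.
\]
For each $u$, the map $\pi\mapsto\pi u$ has fibres of the constant size $[K_{Z,\fq}:K_2]$. So every $x$ lies in $\pi S$ for at most $q^{O(1)}$ elements $\pi$. For uniformly random $\pi$, the probability $p_x$ that $x\in\pi S$ is at most $|S|/|\cC|$.

If $|\pi S|<|S|$, then $\omega$ is fixed by one of at most $|S|^2$ elements of $\cE_q$ determined by $z$. This has probability at most $1/q$. Hence $|\cC|\geq|S|$ and $\sum_xp_x\geq(1-1/q)|S|$. It follows that $p_x\geq|S|/(2|\cC|)$ for all but $2|\cC|/q$ points $x$.

Choose $\lceil2|\cC|(\log q)/|S|\rceil$ elements of $\cP$ independently at random. The expected number of points not covered by their packets is at most $3|\cC|/q$. Fix a choice that achieves this bound, and discard repetitions. Let $Q$ be the orthogonal sum of a block $\Z^{m_0}\otimes\cN_\omega$ for each chosen $(z,\omega)$, and a block $\cF_x$ for each uncovered $x$. Then
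\[
Q\cong\tau^{m_1},\qquad m_1\ll|\Omega|(\log q)/q.
\]

Define $\rho\colon\cF\to Q$ as follows. If $x$ is uncovered, $\rho$ is the identity on $\cF_x$. If $x$ is covered, select a chosen $(z,\omega)$ and an element $u$ with $x=(zu,\omega)$, and send $zu\otimes v$ to $\rho_0(u)\otimes v$ in that block. Define $\beta\colon Q\to\cF$ as multiplication by $|S|$ on the uncovered blocks, and by $y\otimes v\mapsto z\beta_0(y)\otimes v$ on the others.

The maps $\alpha$, $\rho$ and $\beta$ are matrices over $\Z[\Aut\tau]$ of norm at most $q^{O(1)}$. The identity $\beta_0\rho_0=|S|-\phi$ shows that the image of $\beta\rho-|S|$ lies in $\im\alpha$. This has two consequences.

First, $\beta\colon Q\to\overline\cF$ has finite cokernel. So $s^-(\overline\cF)\ll m_1s(\tau)\log q$.

Second, the kernel of the map $\coker\alpha\to\coker\rho\alpha$ induced by $\rho$ is killed by $|S|$. So $\overline\cF$ injects into $(\coker\rho\alpha)^{(q)}$. By Lemmas~\ref{adjoint} and~\ref{slopes}(1), we get $h^+(\overline\cF)\ll m_1s(\tau)\log q$.

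Since $s(\cN)=|\Omega|s(\tau)$, the proposition follows.
\end{proof}

\subsection{Syzygies}

\begin{proof}[Proof of Theorem~\ref{compress}]
We apply the above with $\cN=\cN_k$ and $q=q_k$, and often omit the index $k$.

We first check the hypothesis of Proposition~\ref{sampling}. Let $\gamma\in\cE_q$. It lies in a definite group, so it is semisimple and has an eigenvalue $\mu\neq1$, all of whose conjugates have absolute value $1$. At $\fq$, both $\gamma$ and $\gamma^{-1}$ are conjugate to matrices with entries in $q^{-2}\Z_q$. Hence $q^2(\mu-1)$ is a nonzero algebraic integer of norm at most $q^{O(1)}$. Also, $\gamma$ has the eigenvalue $1$ on $V_1$. So it is non-central modulo every place prime to $q$ and to that norm. In case (I) the primes $q_k$ are bounded, and only finitely many $\gamma$ occur.

By Proposition~\ref{orbitprop}(2), the maximum of $\fix(\gamma,K_k)$ over $\gamma\in\cE_{q_k}$ is tiny. So Proposition~\ref{sampling} applies for large $k$. With \eqref{trivial}, it gives
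\begin{equation}\label{small}
s(H_j(X_H,\overline\cF))\ll q^{-1/2}s(\cN).
\end{equation}

Put $\cK=\ker\alpha$ and $\cI=\ker(\cF\to\overline\cF)$. The modules $\cF$ and $\cF'$ are graded by the $K_Z$-orbits $O\subset\Omega$, and $\alpha$ respects the grading. Hence $\cK$ and $\cI$ are graded too. By Lemma~\ref{slopes}, their pieces over $O$ satisfy $s\leq q^{O(1)}|O|s(\tau)$. The groups $K_{H,p}$ with $p\notin T_k$ act trivially on them. Corollary~\ref{transfer} and $P_{j-1}(m)$ therefore show that
\[
x_k=s(H_{j-1}(X_H,\cK))+s(H_{j-1}(X_H,\cI))
\]
is negligible.

For the rest of the proof, all homology is that of $X_H$. Consider
\[
B_0=\coker\bigl(H_j(\cF')\to H_j(\cF)\bigr),\qquad B_1=\coker\bigl(H_j(\cI)\to H_j(\cF)\bigr).
\]
Over $\R$, short exact sequences of normed $K_H$-modules split orthogonally and equivariantly. So all connecting homomorphisms have finite image. It follows that $B_1$ embeds isometrically in $H_j(\overline\cF)$, with index at most $|H_{j-1}(\cI)_\tors|$.

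The kernel of $B_0\to B_1$ is a quotient of the finite group $\coker(H_j(\cF')\to H_j(\cI))$. The sequence $0\to\cK\to\cF'\to\cI\to0$ is exact after inverting $q$. Hence the prime-to-$q$ part of that finite group has order at most $|H_{j-1}(\cK)_\tors|$.

Let $B$ be the quotient of $B_0$ by the $q$-primary part of $\ker(B_0\to B_1)$. Lemma~\ref{slopes} and \eqref{small} give
\[
s(B)\ll q^{-1/2}s(\cN)+x_k.
\]
By Proposition~\ref{relation}, $\iota$ induces a bounded map $B\to H_j(X,\cN)^{(q)}$. The summand at the base point of $\cV$ gives a map $H_j(X_H,\cN)\to B$ of norm at most $1$, and the composite is the natural map.
\end{proof}

\end{document}
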